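# Every mod $p$ Galois representation of a global field lifts to characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a global field and $p\neq\operatorname{char}F$ a prime. We prove that every continuous representation $\operatorname{Gal}(F^s/F)\to \mathrm{GL}_n(\overline{\mathbb F}_p)$ is the reduction of an irreducible, finitely ramified $p$-adic representation. There is no hypothesis on $p$, on $n$ or on the image. We prove the analogue for split reductive groups, and a local–global principle for geometric lifts of odd representations. As a consequence, every mod $p$ Galois representation of a global function field arises from a cusp form.

## 1. Introduction

Throughout, $F$ is a global field, $p\ne\operatorname{char}F$, $\Gamma=\operatorname{Gal}(F^s/F)$, and $\varepsilon$ is the $p$-adic cyclotomic character. We write $\Gamma_v$ for a decomposition group and $\Gamma_S$ for the maximal quotient unramified outside $S$. Homomorphisms and cocycles are continuous. A *lift* of a mod $p$ representation has coefficients in the integers of some finite extension of $\mathbb Q_p$.

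Chidambaram [Chi] proved that for $g\geq 2$ and $(g,p)\ne(2,2),(2,3),(3,2)$, some representation $\Gamma_{\mathbb Q}\to\mathrm{GSp}_{2g}(\mathbb F_p)$ with cyclotomic similitude does not come from an abelian variety. His obstruction is local, and specific to abelian varieties. The question behind it is whether a mod $p$ representation comes from characteristic zero at all and, if it is odd, whether it comes from a geometric $p$-adic representation.

### Previous results

Ramakrishna [Ram] introduced the method of lifting by allowing auxiliary ramification, and it was developed in [KLR, HR]. A second method uses potential automorphy and requires large image [KW, BLGGT].

The most general results I know are those of Fakhruddin, Khare and Patrikis [FKP1, FKP2]. They assume $p\gg_G0$, together with conditions on the image. These include the vanishing of $H^0$ and $H^1$ of $\operatorname{Gal}(F(\bar\rho,\mu_p)/F)$ on the Tate dual of the adjoint representation. In [FKP2] they conjecture that no such hypotheses are needed. They also note that their methods do not give an irreducible lift even of the trivial two-dimensional representation of a function field. Their results are extended to mod $p^n$ representations in [NP], and adapted in rank two in [DT].

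In the other direction, Scavia [Sca] found, for every odd $p$, mod $p$ representations of $\Gamma_{\mathbb Q}$ that do not lift modulo $p^2$. A general lifting theorem must therefore use ramified coefficients.

### New results

**Theorem A.** *Let $G$ be a split connected reductive group and $\bar\rho:\Gamma\to G(\overline{\mathbb F}_p)$ any homomorphism. If $p=2$, assume that $\bar\rho|_{\Gamma_v}$ has a lift for each real place $v$; this is automatic for $\mathrm{GL}_n$. Then $\bar\rho$ has a finitely ramified lift $\rho$ whose image has Zariski closure containing $G^{\rm der}$ and is finite modulo $G^{\rm der}$.*

For geometric lifts we use the following setting.

**Setting $(\star)$.** $\mathcal O_0$ is the ring of integers of a finite extension $E_0/\mathbb Q_p$, with uniformizer $\varpi_0$ and residue field $k_0$. $G$ is a smooth affine $\mathcal O_0$-group with $G^0$ split reductive and $G/G^0$ finite constant. The derived group $H$ of $G^0$ is nontrivial, has Lie algebra $\mathfrak h$, and satisfies $p\nmid|\pi_1(H)|$. The last condition holds for every $p$ when $H$ is simply connected, as for $\mathrm{GL}_n$ and $\mathrm{GSp}_{2g}$.

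$S$ is a finite nonempty set of places containing those above $p\infty$. With $\nu:G\to G/H$ the quotient map, we are given $\bar\rho:\Gamma_S\to G(k_0)$ and a lift $\mu:\Gamma_S\to(G/H)(\mathcal O_0)$ of $\nu\bar\rho$. We call $\nu\rho$ the *multiplier* of $\rho$.

A lift at a real place is *odd* if the fixed space of complex conjugation on $\mathfrak h[1/p]$ has dimension equal to the number of positive roots.

**Theorem B.** *In $(\star)$, let $F$ be totally real. Suppose that for each $v\in S$, $\bar\rho|_{\Gamma_v}$ has a lift $\rho_v$ with multiplier $\mu$, odd if $v\mid\infty$, and de Rham with regular Hodge–Tate weights if $v\mid p$. Then $\bar\rho$ has a geometric lift $\rho$ with multiplier $\mu$ whose image has Zariski closure containing $H$.*

*For each finite $v\in S$ we can also prescribe an irreducible component through $\rho_v$ of the generic fibre of the local lifting ring with multiplier $\mu$, and require $\rho|_{\Gamma_v}$ to be conjugate to a point on it. For $v\mid p$ the ring meant is the potentially semistable ring with the inertial and Hodge types of $\rho_v$.*

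**Corollary C.** *If $F$ is a function field, every $\bar\rho:\Gamma\to\mathrm{GL}_n(\overline{\mathbb F}_p)$ is the reduction of a lattice in the Galois representation attached to a cuspidal automorphic representation of $\mathrm{GL}_n(\mathbb A_F)$.*

This is the automorphy conjectured in [FKP2] for $\mathrm{GL}_n$ over function fields. It concerns $\bar\rho$ itself, not only its semisimplification.

**Corollary D.** *Let $p$ be any prime, and let $\bar\rho:\Gamma_{\mathbb Q}\to\mathrm{GSp}_{2g}(\overline{\mathbb F}_p)$ send complex conjugation to an element of similitude $-1$. Then $\bar\rho$ has a geometric lift with regular weights if and only if $\bar\rho|_{\Gamma_p}$ has a de Rham lift with regular weights.*

**Corollary E.** *For $p\geq5$, every odd $\bar\rho:\Gamma_{\mathbb Q}\to\mathrm{GL}_2(\overline{\mathbb F}_p)$, reducible or not, is the reduction of a lattice in the representation attached to a newform.*

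For $p\ge5$ this removes the exceptional case in [FKP2, Theorem B]. None of our results bounds the auxiliary ramification or the coefficient field.

All of them follow from one theorem. Let $\rho_v$ be a local lift over $\mathcal O$, with fraction field $E$. A *family through $\rho_v$* is a homomorphism $f=\kappa\rho_v$, where $\kappa:\Gamma_v\to H(\mathcal O[[x_1,\dots,x_d]])$ and $\kappa|_{x=0}=1$, such that
$$df:E^d\to Z^1(\Gamma_v,\mathfrak h_E),\qquad e_i\mapsto(\partial\kappa/\partial x_i)|_{x=0},$$
is injective and its image $V(f)$ contains the coboundaries. The group $\Gamma$ permutes the simple factors of $H$ through $\bar\rho$. Since $p\nmid|\pi_1(H)|$, we get a decomposition $\mathfrak h=\bigoplus\mathfrak a$ with one summand for each orbit. We call the summands *blocks*.

**Main Theorem.** *In $(\star)$, suppose given for each $v\in S$ a lift $\rho_v:\Gamma_v\to G(\mathcal O_0)$ with multiplier $\mu$ and a family $f_v$ through it. Assume that for each block $\mathfrak a$,*
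$$\sum_{v\in S}\Big(\dim\big(V(f_v)\cap Z^1(\Gamma_v,\mathfrak a_{E_0})\big)-\operatorname{rank}\mathfrak a\Big)\geq0. \tag{1}$$
*Then $\bar\rho$ has a finitely ramified lift $\rho$ with multiplier $\mu$, whose image has Zariski closure containing $H$, such that $\rho|_{\Gamma_v}$ is conjugate to a specialization of $f_v$ for all $v\in S$.*

### Method

We work over a ring $\mathcal O$ containing so many $p$-power roots of unity that $\mathcal O/\varpi^{N_0}$ has characteristic $p$ for a suitable $N_0$.

1. Modulo $\varpi^{N_0}$, lifting is a split embedding problem. We solve it with maximal image, and with inertia groups that lift to characteristic zero. This needs a version of Shafarevich's theorem with prescribed inertia (§3).
2. Large image makes the obstruction groups small, apart from classes such as the derivative of the representation with respect to $\varpi$. We remove these with a few primes at which inertia acts by $p$-power roots of unity (§4). A Newton iteration then gives lifts of any precision, at the cost of new primes at each step (§6).
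3. At high precision we bound the dual Selmer group, and the iteration continues without new primes (§7).

Several ideas are borrowed. The use of Chevalley–Warning in §3 is Shafarevich's shrinking argument [NSW, §9.6], applied here to a variant of the cube groups of [HK]. Lemma 2.2 adapts an argument of Neukirch [NSW, §9.5], closely related to the doubling method of [KLR]; for its treatment of involutions compare [FIMR]. Section 7 follows the strategy of [Ram] and of the relative deformation theory of [FKP1].

## 2. Tools from duality

Finite sets of places denoted $\Sigma$ are nonempty and contain the places above $p\infty$. For a finite $p$-primary module $M$, put $M^*=\operatorname{Hom}(M,\mu_{p^\infty})$.

When a finite place $v\nmid p$ is introduced, we may choose $\Gamma_v$, a Frobenius lift $\sigma_v$, and an element $\tau_v$ generating tame inertia. Write $q_v=\varepsilon(\sigma_v)$. We fix $\zeta_p$, identify $\mu_p$ with $\mathbb F_p$ as a group, and normalize $\tau_v$ to multiply a $p$-th root of a uniformizer by $\zeta_p$.

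Suppose $pM=0$, $\Gamma_v$ acts trivially on $M$ and $\mu_p$, and one of $z\in H^1(\Gamma_v,M)$, $\psi\in H^1(\Gamma_v,M^*)$ is unramified. With a suitable sign convention, the local pairing is then
$$\langle z,\psi\rangle_v=\langle z(\tau_v),\psi(\sigma_v)\rangle-\langle z(\sigma_v),\psi(\tau_v)\rangle. \tag{2}$$

### The obstruction

A *lifting problem* consists of an extension of profinite groups $1\to M\to\mathcal E\to\mathcal E'\to1$, a homomorphism $\rho':\Gamma_\Sigma\to\mathcal E'$, and lifts $\rho_v:\Gamma_v\to\mathcal E$ of $\rho'|_{\Gamma_v}$ for $v\in\Sigma$. A *solution* is a lift $\Gamma_\Sigma\to\mathcal E$ that is $M$-conjugate to $\rho_v$ at each $v\in\Sigma$.

Choose a continuous set-theoretic lift $\tilde\rho$ of $\rho'$, and put
$$e(\gamma,\gamma')=\tilde\rho(\gamma)\tilde\rho(\gamma')\tilde\rho(\gamma\gamma')^{-1},\qquad b_v=\tilde\rho\,\rho_v^{-1}.$$
Then $de=0$ and $db_v=e|_{\Gamma_v}$. So $(e,(b_v))$ defines a class in compactly supported cohomology $H^2_c(\Gamma_\Sigma,M)$, which vanishes exactly when there is a solution. By Poitou–Tate duality this group is dual to the finite group $H^1(\Gamma_\Sigma,M^*)$ ([Mil, II.3], [Nek, Ch. 5]). We obtain a character $\operatorname{ob}$ of $H^1(\Gamma_\Sigma,M^*)$ with the following standard properties.

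* **(O1)** There is a solution if and only if $\operatorname{ob}=0$.
* **(O2)** Twisting the $\rho_v$ by cocycles $z_v$ adds $\sum_v\langle z_v,\cdot\rangle_v$ to $\operatorname{ob}$ (this fixes its sign). Hence, given subgroups $B\subset H^1(\Gamma_\Sigma,M^*)$ and $L_v\subset H^1(\Gamma_v,M)$, if $\operatorname{ob}$ kills the elements of $B$ orthogonal to all $L_v$, then a twist by elements of the $L_v$ makes $\operatorname{ob}$ kill $B$.
* **(O3)** $\operatorname{ob}$ is functorial in the extension. Its values on $H^1(\Gamma_\Sigma,M^*)$ are unchanged if we add places with unramified local lifts.

In the next two lemmas we use the following data:

* finite Galois extensions $K\subset L$ of $F$, unramified outside $\Sigma$, with $\mu_{p^3}\subset K$;
* a finite $\mathbb F_p[\Delta]$-module $M$, where $\Delta=\operatorname{Gal}(K/F)$;
* elements $X_1,\dots,X_s$ spanning $M$ over $\mathbb F_p$, and elements $\gamma_1,\dots,\gamma_s\in\operatorname{Gal}(L/K)$.

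**Lemma 2.1.** *Suppose the obstruction of a lifting problem with kernel $M$ kills $H^1(L/F,M^*)$. Then there are a finite set $Q$ disjoint from $\Sigma$ and a lift $\rho:\Gamma_{\Sigma\cup Q}\to\mathcal E$, $M$-conjugate to $\rho_v$ for $v\in\Sigma$, such that each $v\in Q$ has an index $i$ with $\sigma_v|_L=\gamma_i$ and $\rho(\tau_v)=X_i$. Each index can be made to occur as often as we wish.*

*Proof.* Consider the functionals $\psi\mapsto\langle X_i,\psi(\sigma)\rangle$ on $H^1(\Gamma_\Sigma,M^*)$, where $\sigma|_L=\gamma_i$. Taking differences shows that a class killed by all of them vanishes on $\Gamma_L$. So $-\operatorname{ob}$ is a finite sum of these functionals. We may add $p$ copies of any of them to the sum.

By Chebotarev, realize the terms by distinct places $v\notin\Sigma$. At each, twist an unramified local lift so that $\tau_v\mapsto X_i$. By (2), the new obstruction kills the classes unramified at these places. Now apply (O2), with $L_v$ the unramified classes at the new places and $L_v=0$ elsewhere, and then (O1). ∎

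**Lemma 2.2.** *Let $Q\subset\Sigma$ consist of finite places prime to $p$ that split completely in $K$, and let $z_v\in M$ for $v\in Q$. Assume that every homomorphism $\varphi:\operatorname{Gal}(L/K)\to\mathbb F_p$ satisfies*
$$\varphi(\gamma_i)=0\ \text{ for all } i,\qquad \sum_{v\in Q}\varphi(\tau_v)z_v=0.$$
*Then there are a finite set $Q'$ disjoint from $\Sigma$ and $\eta\in H^1(\Gamma_{\Sigma\cup Q'},M)$ such that:*

* *$\eta$ is locally trivial at $\Sigma\setminus Q$;*
* *$\eta(\tau_v)=0$ and $\eta(\sigma_v)=z_v$ for $v\in Q$;*
* *each $v\in Q'$ has an index $i$ with $\sigma_v|_L=\gamma_i$, $\eta(\sigma_v)=0$ and $\eta(\tau_v)=X_i$.*

*Proof.* We may assume that the $X_i$ form a basis. We first treat one index $i$. Let $a_v$ be the $X_i$-coordinate of $z_v$.

*Step 1: characters ramified at one prime.* Let $W=\operatorname{Hom}(\Gamma_{K,\Sigma},\mathbb F_p)$. Call a prime $\mathfrak P$ of $K$ *admissible* if it lies outside $\Sigma$, has degree one over $F$, has Frobenius class $\gamma_i$ in $L/K$, and satisfies
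$$\varphi(\sigma_{\mathfrak P})=\sum_{v\in Q}a_v\varphi(\tau_v)\quad\text{for all }\varphi\in W.$$
By hypothesis these conditions are compatible, so they define a nonempty Chebotarev set.

By Poitou–Tate and (2), for each admissible $\mathfrak P$ we can choose $\chi_{\mathfrak P}:\Gamma_K\to\mathbb F_p$ with the following properties. It is ramified only at $\mathfrak P$, and $\chi_{\mathfrak P}(\tau_{\mathfrak P})=1$. It has Frobenius value $a_v$ at the prime determined by $\Gamma_v$, for $v\in Q$. It is locally trivial at all other places above $\Sigma$.

*Step 2: reciprocity.* Let $\mathfrak P,\mathfrak Q$ be admissible, and either equal or above distinct places of $F$. Define a function on $\Delta\setminus\{1\}$ by
$$\ell(\mathfrak P,\mathfrak Q)(g)=\chi_{\mathfrak P}(\sigma_{g\mathfrak Q}).$$
For such functions put $u^*(g)=\bar\varepsilon(g)u(g^{-1})$. The conjugate $g\chi_{\mathfrak Q}$ has value $\bar\varepsilon(g)^{-1}$ at $\tau_{g\mathfrak Q}$. Reciprocity for $\chi_{\mathfrak P}\cup g\chi_{\mathfrak Q}$ therefore gives
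$$\ell(\mathfrak P,\mathfrak Q)=\ell(\mathfrak Q,\mathfrak P)^*.$$

Call $\theta=\ell(\mathfrak P,\mathfrak P)$ the *spin* of $\mathfrak P$. We claim that $\theta+u+u^*=0$ for some $u$. For odd $p$ take $u=-\theta/2$. For $p=2$ it suffices to show that $\theta(g)=0$ for every involution $g$.

Let $\chi_{\mathfrak P}$ correspond to $K(\sqrt x)$. Multiplying $x$ by a square, we make it close to $1$ at all places above $\Sigma\setminus Q$, of valuation $1$ at $\mathfrak P$, and a unit at $g\mathfrak P$. Its other valuations are even. Put $a=(x+gx)/2$ and $b=(x-gx)/2$, and consider over $K^g$ the symbol
$$(a,\ 1-a^2/b^2),\qquad 1-a^2/b^2=-x\cdot gx/b^2 .$$
It is trivial above $\Sigma\setminus Q$, where $a$ is a square.

All other places are odd and unramified in $K/K^g$. At such a place $w$ not below $\mathfrak P$, the second entry has even valuation, so the symbol is trivial if $w(a)$ is even. If $w(a)$ is odd, then $w(b)<w(a)$, because $\min(w(a),w(b))=\min(w(x),w(gx))$ is even. In that case the second entry is a square.

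By the product formula the symbol is also trivial below $\mathfrak P$, so the unit $a$ is a square there. Now $x\equiv2a\pmod{g\mathfrak P}$ and $\sqrt2\in K$. Hence $x$ is a square at $g\mathfrak P$, which proves the claim.

*Step 3: a cycle of primes.* Fix such a $u$ for each spin $\theta$. We want admissible primes $\mathfrak P_1,\dots,\mathfrak P_{p+1}$, above distinct places and with a common spin, such that for $j<j'$
$$\ell(\mathfrak P_j,\mathfrak P_{j'})=\begin{cases}u&j'=j+1,\\ u^*&(j,j')=(1,p+1),\\ 0&\text{otherwise.}\end{cases}$$

Keep one list for each spin, initially empty. The conjugates of the characters already chosen are each ramified at their own prime outside $\Sigma$. So they are independent of each other and of the admissibility condition. By Chebotarev we can choose a new admissible $\mathfrak Q$ for which $\ell(\mathfrak P,\mathfrak Q)$, for every listed $\mathfrak P$, has the value required to append $\mathfrak Q$ to the list containing $\mathfrak P$. Append $\mathfrak Q$ to the list of its own spin. There are finitely many spins, so some list reaches length $p+1$.

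Put $\chi=\sum_j\chi_{\mathfrak P_j}$. Above $\Sigma$ it has the same local components as each summand. For $g\neq1$ we have $\chi(\sigma_{g\mathfrak P_j})=\theta+u+u^*=0$. Changing $\sigma_{\mathfrak P_j}$ by a power of $\tau_{\mathfrak P_j}$, we also get $\chi(\sigma_{\mathfrak P_j})=0$. By the double coset formula, $\eta_i=\operatorname{cor}_{K/F}(\chi X_i)$ solves the problem for the values $a_vX_i$.

*Step 4: all indices.* Before treating the next index, add the new places to $\Sigma$ and adjoin to $L$ the fields cut out by the conjugates of $\chi$. This replaces $\operatorname{Gal}(L/K)$ by $\operatorname{Gal}(L/K)\times\mathbb F_p^\Delta$. Replace each $\gamma_j$ by $(\gamma_j,0)$. The hypotheses persist, and $\eta_i$ is locally trivial at all places chosen later. Finally take $\eta=\sum\eta_i$. ∎

## 3. Shafarevich's theorem with prescribed inertia

Let $K/F$ be finite Galois with group $\Delta$, unramified outside $S$, and containing $\mu_{p^a}$ with $a\geq3$. A *marked group of length $j$* consists of:

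* a finite group $P$ of exponent dividing $p^a$, with an action of $\Delta$;
* a $\Delta$-stable series $P=P_1\supset\dots\supset P_{j+1}=1$ with $[P,P_i]P_i^p\subset P_{i+1}$;
* a subset $C\ni1$ such that $C\cap P_i$ generates $P_i/P_{i+1}$ for every $i$.

**Theorem 3.1.** *For every marked group and every $b\geq1$, there are a finite set $Q$ of places outside $S$, split completely in $K$, and a lift $\rho:\Gamma_{S\cup Q}\to P\rtimes\Delta$ of $\Gamma\to\Delta$ such that:*

1. *for $v\in S$, $\rho|_{\Gamma_v}$ is $P$-conjugate to $\Gamma_v\to\Delta$;*
2. *for $v\in Q$, $\rho(\tau_v)\in C$, and each element of $C$ occurs for at least $b$ places;*
3. *for $v\in Q$, $\rho(\sigma_v)=1$.*

*In particular $\rho$ is surjective.*

*Proof.* We begin with a construction. For $\omega\in\{0,1\}^n$ and $I\subset\{1,\dots,n\}$, put $\omega_I=\prod_{i\in I}\omega_i$. Let $P^\square_i$ be the group of functions $\{0,1\}^n\to P$ generated by
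$$g^{\omega_I}\qquad(g\in P_l,\quad i\le l\le j,\quad 1\le|I|\le2^l).$$
We have $[g^{\omega_I},g'^{\,\omega_{I'}}]=[g,g']^{\omega_{I\cup I'}}$. It follows that $P^\square=P_1^\square$ is a marked group of length $j$, marked by $1$ and those generators with $g\in C$. Evaluation at $\omega$ is a $\Delta$-equivariant homomorphism $P^\square\to P$ preserving the series and the marking. At $\omega=0$ it is trivial.

We use two facts.

**(P)** Let $f,f'\in P^\square$, and let $\Psi$ be any function from $P\times P$ to an $\mathbb F_p$-vector space. Then $\omega\mapsto\Psi(f(\omega),f'(\omega))$ is a polynomial of degree at most $d=2^j|P|^2$, a bound independent of $n$.

Indeed, in $\mathbb F_p[P\times P]$ the element $(f(\omega),f'(\omega))$ is a product of factors $1+\omega_I(g-1)$. The $|P|^2$-th power of the augmentation ideal is zero, and $\Psi$ extends linearly to the group algebra.

**(CW)** A bounded number of polynomials over $\mathbb F_p$ of bounded degree that vanish at $0$ have a common nonzero zero in $\{0,1\}^n$, once $n$ is large. This is Chevalley–Warning after the substitution $\omega_i=x_i^{p-1}$.

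We now argue by induction on $j$, for all marked groups at once. The case $j=0$ is trivial. Put $M=P_j$, a central subgroup.

*Step 1: the theorem holds with (3) weakened to $\rho(\sigma_v)\in P_j$.*

Let $P'=P/M$, marked by the image $C'$ of $C$. Apply the induction hypothesis to $P'^\square$ with multiplicity $b|P|$. We get $\rho^\square$ and $Q$. Evaluation gives homomorphisms $\rho_\omega:\Gamma_{S\cup Q}\to P'\rtimes\Delta$, surjective for $\omega\ne0$.

Choose a set-theoretic section $s:P'\to P$, and sections $s_v:C'\to C$ for $v\in Q$, all preserving $1$. For each $i\le n$ and $g\in C\setminus M$, with image $\bar g\in C'$, reserve $b$ places with $\rho^\square(\tau_v)=\bar g^{\,\omega_i}$, and arrange that $s_v(\bar g)=g$ at these places.

Define a lifting problem for $\rho_\omega$ with kernel $M$ as follows.

* For $v\in Q$, the local lift is $\sigma_v\mapsto1$, $\tau_v\mapsto s_v(\rho_\omega(\tau_v))$. This is a homomorphism because $q_v\equiv1\pmod{p^a}$.
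* For $v\in S$, write $\rho^\square|_{\Gamma_v}$ as the conjugate of $\Gamma_v\to\Delta$ by some $h_v\in P'^\square$. The local lift is the conjugate of $\Gamma_v\to\Delta$ by $s(h_v(\omega))$.

The Galois module $M$ does not depend on $\omega$. Compute the obstruction cocycle $(e_\omega,(b_{v,\omega}))$ using $s$. Each of its values has the form considered in (P), and it is zero at $\omega=0$. A function on $\{0,1\}^n$ has a unique multilinear expansion, whose coefficients are linear combinations of its values. So the obstruction cocycle is a polynomial in $\omega$ of degree at most $d$, with cocycles as coefficients. For $\psi\in Z^1(P'\rtimes\Delta,M^*)$, the cocycle $\psi\circ\rho_\omega$ is likewise polynomial of degree at most $d$.

By bilinearity, $\operatorname{ob}_\omega(\psi\circ\rho_\omega)$ is a polynomial of degree at most $2d$ vanishing at $0$. Let $\psi$ run through a basis. By (CW), for large $n$ there is an $\omega\neq0$ for which $\operatorname{ob}_\omega$ kills $H^1(L/F,M^*)$, where $L$ is the field cut out by $\rho_\omega$.

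Apply Lemma 2.1, with the $X_i$ running through $C\cap M$ and all $\gamma_i=1$. The reserved places account for $C\setminus M$ in (2), and the new places account for $C\cap M$.

*Step 2: correcting Frobenius.*

Apply Step 1 to $P^\square$, and evaluate to get $\rho_\omega:\Gamma_{S\cup Q}\to P\rtimes\Delta$. For $\omega\neq0$ it satisfies (1) and (2), and $\rho_\omega(\sigma_v)\in M$. For $\varphi\in\operatorname{Hom}(P,\mathbb F_p)$, the function
$$\omega\longmapsto\sum_{v\in Q}\varphi(\rho_\omega(\tau_v))\,\rho_\omega(\sigma_v)\in M$$
is a polynomial of degree at most $d$ vanishing at $0$, by (P). By (CW), for large $n$ all these functions vanish at some $\omega\ne0$.

Apply Lemma 2.2 with $z_v=-\rho_\omega(\sigma_v)$, with $L$ cut out by $\rho_\omega$, and with $X_i,\gamma_i$ as before. The twist of $\rho_\omega$ by $\eta$ satisfies (1)–(3). ∎

## 4. Rigidity in characteristic $p$

In this section $R$ is a complete discrete valuation ring with uniformizer $\varpi$ and finite residue field $k$ of characteristic $p$. We regard the split group $H$ over $R$.

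Fix a split maximal torus $T_H$ with Lie algebra $\mathfrak t$, root groups $u_\alpha$, and a Chevalley basis $X_\alpha,H_\alpha$. Since $p\nmid|\pi_1(H)|$, the $H_\alpha$ for simple $\alpha$ form a basis of $\mathfrak t$. Let $\Lambda$ be the coweight lattice, and put
$$U_j=\ker\big(H(R)\to H(R/\varpi^j)\big),\qquad \mathfrak h_r=\mathfrak h/\varpi^r.$$
Thus $U_j/U_{j+r}\cong\mathfrak h_r$ for $r\le j$.

**Lemma 4.1.** *The elements $\operatorname{Ad}(g)(xX_\alpha)$, with $g\in H(R)$ and $x\in R$, generate $\mathfrak h$ additively. If $p\in\varpi^{j+1}R$, then $U_{3j}\subset\overline{[U_j,U_j]}$.*

*Proof.* The first assertion follows from $\operatorname{Ad}(u_{-\alpha}(1))X_\alpha=X_\alpha\pm H_\alpha\pm X_{-\alpha}$.

For $b=1+\varpi^j$, the valuation of $b^2-1$ is at most $2j$, and $[\alpha^\vee(b),u_\alpha(x)]=u_\alpha((b^2-1)x)$. So the normal subgroup $[U_j,U_j]$ of $H(R)$ contains every $u_\alpha(\varpi^{3j}R)$. By the first assertion, the conjugates of these groups fill each layer $U_i/U_{i+1}$ with $i\geq3j$. ∎

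Now let $R=k[[\varpi]]$, and let $z\in1+\varpi R$ satisfy $dz/d\varpi\neq0$. Let $\lambda\in\Lambda$ act on $H$ through the element $\lambda(z)$ of the adjoint torus, and put $\Pi^\flat=U_1\rtimes\Lambda$. Call a cocycle $\psi$ of $\Pi^\flat$ with values in $\mathfrak h^\vee\otimes N$, for an $R$-module $N$, *constrained* if $\psi(\lambda)|_{\mathfrak t}=0$ for all $\lambda\in\Lambda$. It suffices to check this on generators of $\Lambda$. Coboundaries are constrained.

**Proposition 4.2.** *There is an integer $c_1$ such that, for all $m$, $\varpi^{c_1}$ kills $H^0(\Pi^\flat,\mathfrak h^\vee/\varpi^m)$ and the class of every constrained cocycle with values in $\mathfrak h^\vee/\varpi^m$.*

*Proof.* Put $\mathbb K=k((\varpi))$ and $V=\mathfrak h^\vee\otimes\mathbb K=V_0\oplus\bigoplus_\beta V_\beta$. For $\ell\in V_0$ we have $(X_\alpha\ell)(X_{-\alpha})=\pm\ell(H_\alpha)$. Hence
$$V_0\longrightarrow\bigoplus_{\alpha\text{ simple}}V_\alpha,\qquad \ell\mapsto(X_\alpha\ell)_\alpha, \tag{3}$$
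is an isomorphism. In particular $V^{U_j}=V^H=0$ for all $j$. We claim that every constrained cocycle $\psi:\Pi^\flat\to V$ is a coboundary.

*The torus.* Let $\lambda_0\in\Lambda$ be regular. Then $\lambda_0-1$ is invertible on $\bigoplus V_\beta$, so we may assume $\psi(\lambda_0)=0$. Put $T_1=T_H(R)\cap U_1$. For $s$ in the abelian group $T_1\times\Lambda$, we get $\psi(s)\in V^{\lambda_0}=V_0$. In particular $\psi|_\Lambda=0$.

*The root groups.* Fix a root $\alpha$. Put $\phi(x)=\psi(u_\alpha(x))$ for $x\in\varpi R$, and write $\phi_\beta$ for its weight components. The cocycle relation gives
$$\phi(x+y)=\phi(x)+u_\alpha(x)\phi(y),\qquad \phi(\alpha(s)x)=s\phi(x)-\alpha(s)x\,X_\alpha\psi(s). \tag{4}$$
Taking $s\in\Lambda$ orthogonal to $\alpha$ shows that $\phi=\phi_{-\alpha}+\phi_0+\phi_\alpha$.

The component $\phi_{-\alpha}$ is additive. Let $A$ be the group of squares in $1+\varpi R$. Taking $s\in\alpha^\vee(1+\varpi R)$ gives $\phi_{-\alpha}(ax)=a^{-1}\phi_{-\alpha}(x)$ for $a\in A$. For every $p$, if $a,b\in A$ then $a+b-1\in A$. So $\phi_{-\alpha}$ is killed by
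$$\frac1a+\frac1b-1-\frac1{a+b-1}=-\frac{(a+b)(a-1)(b-1)}{ab(a+b-1)}.$$
This is nonzero when $1,a,b$ are distinct, so $\phi_{-\alpha}=0$.

It follows that $\phi_0$ is additive. Choosing $s\in\Lambda$ with $\alpha(s)=z$ gives $\phi_0(zx)=\phi_0(x)$. So $\phi_0$ vanishes on the ideal $I=(z-1)\varpi R$.

On $I$, the map $\phi=\phi_\alpha$ is additive and continuous, and commutes with multiplication by $z$. It therefore extends to a $\mathbb K_0$-linear map $\phi:\mathbb K\to V_\alpha$, where $\mathbb K_0=\mathbb F_p((z-1))$. Since $dz/d\varpi\ne0$, the finite extension $\mathbb K/\mathbb K_0$ is separable.

Consider the set of $a\in\mathbb K$ for which $\phi\circ a-a\circ\phi$ is $\mathbb K$-linear. It is a $\mathbb K_0$-subalgebra, and it contains $A$ by (4). So it equals $\mathbb K$; for $p=2$ this uses separability. Then $a\mapsto\phi\circ a-a\circ\phi$ is a $\mathbb K_0$-derivation of $\mathbb K$, hence zero. Thus
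$$\psi(u_\alpha(x))=x\,v_\alpha\quad(x\in I)\qquad\text{for some }v_\alpha\in V_\alpha.$$
Now (4) gives $X_\alpha\psi(s)=0$ for all $\alpha$. So $\psi|_{T_1}=0$ by (3).

*Proof of the claim.* By (3), we can subtract the coboundary of an element of $V_0$ so that $v_\alpha=0$ for all simple $\alpha$. Apply $\psi$ to the identity
$$u_\alpha(x)u_{-\alpha}(y)=u_{-\alpha}(y/w)\,\alpha^\vee(w)\,u_\alpha(x/w),\qquad w=1+xy.$$
The components of weight $-\alpha$ give $yv_{-\alpha}=(y/w)v_{-\alpha}$. So $v_{-\alpha}=0$ for simple $\alpha$.

Choose $j$ with $\varpi^j\in I$. By the cocycle relation, $\psi|_{U_j}$ is the restriction of a regular function on the big cell of $H_{\mathbb K}$. It vanishes on the subgroup generated by the $u_{\pm\alpha}(\varpi^jR)$ with $\alpha$ simple, which is Zariski dense. So $\psi|_{U_j}=0$. Since $U_j$ is normal, $\psi$ takes values in $V^{U_j}=0$. This proves the claim.

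*Finite coefficients.* By Lemma 4.1, $\Pi^\flat$ is topologically finitely generated. So the constrained cocycles with values in $\mathfrak h^\vee\otimes\mathbb K/R$ form a cofinitely generated $R$-module. Its maximal divisible submodule has finite index and comes from $V$-valued constrained cocycles, so it consists of coboundaries. Hence there are finitely many constrained classes with coefficients in $\mathfrak h^\vee\otimes\mathbb K/R$. Similarly $H^0(\Pi^\flat,\mathfrak h^\vee\otimes\mathbb K/R)$ is finite. The cohomology sequence of multiplication by $\varpi^m$ on $\mathfrak h^\vee\otimes\mathbb K/R$ finishes the proof. ∎

## 5. Starting the lift

Sections 5–7 prove the Main Theorem. Restricting each $f_v$ to a linear subspace, we may assume that $V(f_v)$ is the direct sum of its intersections with the spaces $Z^1(\Gamma_v,\mathfrak a_{E_0})$.

### The coefficient ring

Fix compatible roots of unity $\zeta_{p^n}$ and put $E_n=E_0(\zeta_{p^n})$. For large $n$ its residue field is a fixed field $k$. A choice of uniformizer identifies $\mathcal O_{E_n}/p$ with $k[[\varpi]]/\varpi^{e_n}$, where $p\mid e_n$ and $e_n\to\infty$. Let $z_n\in1+\varpi k[[\varpi]]$ represent $\zeta_{p^n}$. Then
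$$\Omega_{\mathcal O_{E_n}/\mathbb Z_p[\zeta_{p^n}]}\otimes\mathbb F_p\cong k[[\varpi]]/(\varpi^{e_n},\,dz_n/d\varpi).$$
The different of $E_n/\mathbb Q_p(\zeta_{p^n})$ has $p$-adic valuation $O(p^{-n})$ [Tat, §3.2]. So $dz_n/d\varpi$ has bounded $\varpi$-adic valuation for large $n$. A subsequence of the $z_n$ therefore converges to some $z$ with $dz/d\varpi\neq0$.

Let $c_1$ be the constant of Proposition 4.2 for this $z$, and put
$$m=2c_1+1,\qquad N_0=4m.$$
Fix a finite generating set $\Lambda_0$ of $\Lambda$ consisting of regular coweights. Choose $n$ so that:

* $z_n\equiv z\pmod{\varpi^{N_0}}$;
* $\varpi^{N_0}$ divides $\varpi_0$ in $\mathcal O_{E_n}$;
* $p^n\nmid\langle\beta,\lambda\rangle$ for all roots $\beta$ and all $\lambda\in\Lambda_0$.

From now on $E=E_n$, with integers $\mathcal O$, uniformizer $\varpi$ and normalized valuation $\operatorname{val}$. The groups $U_j$ and $\mathfrak h_r$ are taken over $\mathcal O$.

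### The group $\mathcal G$

Let $T\supset T_H$ be a split maximal torus of $G^0$. For $\lambda\in\Lambda$, let $y_\lambda$ be the image of $p^{-n}\lambda$ in $X_*(T_H)\otimes\mathbb Q_p/\mathbb Z_p=T_H(\overline{\mathbb Z}_p)[p^\infty]$. These elements form a finite $p$-group $Y$. They may be defined only over an extension of $\mathcal O$. However, conjugation by $y_\lambda$ is the $\mathcal O$-automorphism $\lambda(\zeta_{p^n})$ of $H$, which is trivial modulo $\varpi$.

Put $\Pi=U_1Y$, a pro-$p$ group. It is normalized by $H(\mathcal O)$, because $[H(\mathcal O),Y]\subset U_1$. It is also normalized by the normalizer of $T_H$ in $G(\mathcal O)$. Split maximal tori of $H$ are $H(\mathcal O)$-conjugate, so $G(\mathcal O)$ normalizes $\Pi$. Define
$$\mathcal G=\Pi\cdot G(\mathcal O).$$
This profinite group acts on $\mathfrak h$, and all $U_j$ are normal in it. By the choice of $n$, the group $\Pi/U_{N_0}$ is a quotient of $\Pi^\flat$, compatibly with the actions on $\mathfrak h_m$.

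A *level $N$ representation* is a homomorphism $\Gamma_\Sigma\to\mathcal G/U_N$.

**Lemma 5.1.** *Let $N\geq2r$, and let $\rho_N$ be a level $N$ representation with local lifts $r_v:\Gamma_v\to\mathcal G$ for $v\in\Sigma$. Consider the problem of lifting $\rho_N\bmod U_{N+1-r}$ to level $N+1$, with local lifts $r_v\bmod U_{N+1}$. Its obstruction kills every class in $H^1(\Gamma_\Sigma,\mathfrak h_r^*)$ that is killed by $\varpi^{r-1}$.*

*Proof.* This problem is the image of the problem of lifting $\rho_N$ to level $N+r$. The map on kernels, $U_N/U_{N+r}\to U_{N+1-r}/U_{N+1}$, is multiplication by $\varpi^{r-1}$ on $\mathfrak h_r$. Apply (O3). ∎

### Local types

The definition of a family makes sense for $\mathcal G$-valued $\rho_v$. Put $Z(f)=V(f)\cap Z^1(\Gamma_v,\mathfrak h)$. We say that $f$ has *defect at most $D$* if $\varpi^DZ(f)\subset df(\mathcal O^d)$. For $t\in T(\mathcal O)Y$ put
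$$\operatorname{disc}t=\sum_\beta\operatorname{val}(\beta(t)-1),$$
summed over all roots. We use two kinds of tame representations.

* *Root type:* $\sigma_v\mapsto t\in T(\mathcal O)$ and $\tau_v\mapsto u_\alpha(x)$, where $\alpha(t)=q_v$.
* *Torus type:* $\sigma_v\mapsto t\in T(\mathcal O)$ and $\tau_v\mapsto y\in Y$, where $y^{q_v}=y$.

In root type, we obtain a family by replacing $x$ with $x+x_0$, replacing $t$ with $t\prod\lambda_i(1+x_i)$, and conjugating by $\prod_\beta u_\beta(x_\beta)$. Here the $\lambda_i$ form a basis of the cocharacters of $T_H$ orthogonal to $\alpha$. In torus type, we keep $y$ fixed, use a basis of all cocharacters of $T_H$, and conjugate in the same way.

The values of $df$ at $\sigma_v$ and $\tau_v$ have a triangular maximal minor. It shows that these are families of defect at most $\operatorname{disc}t$ in root type, and at most $\min(\operatorname{disc}t,\operatorname{disc}y)$ in torus type, whenever these numbers are finite. In both cases $V(f)$ is a direct sum over the blocks, and the summand for $\mathfrak a$ has dimension $\operatorname{rank}\mathfrak a$. So such places contribute zero to (1).

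### The first representation

The map $\mathcal O_0\to\mathcal O/\varpi^{N_0}$ factors through $k_0$. Since $\nu$ is smooth, there is a unique $\rho^0:\Gamma_S\to G(\mathcal O)/U_{N_0}$ with multiplier $\mu$ that equals $\bar\rho$ modulo $\varpi^{N_0}$. For $v\in S$, the given $\rho_v$ lifts $\rho^0|_{\Gamma_v}$.

Let $P=\Pi/U_{N_0}$, with $\Gamma$ acting by conjugation through $\rho^0$. Filter $P$ first by the groups $U_1Y^{p^i}$ and then by the $U_j$. Let $C$ be the image of
$$Y\cup\{g\,u_\alpha(x)g^{-1}: g\in H(\mathcal O),\ x\in\varpi\mathcal O,\ \alpha\text{ a root}\}.$$
By Lemma 4.1 these data satisfy the conditions for a marked group.

Let $T'\subset T(\mathcal O)$ be the kernel of reduction modulo $\varpi^{N_0}$. For each root $\alpha$, the map $(\alpha,\nu):T\to\mathbb G_m\times G^0/H$ is a surjection of tori, hence open on $\mathcal O$-points. So we can choose a finite Galois extension $K_0/F$, unramified outside $S$, such that:

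* $\Gamma_{K_0}$ acts trivially on $P$, and $\bar\rho(\Gamma_{K_0})=1$;
* $\mu_{p^a}\subset K_0$, where $a\geq3$ and $p^a$ kills $P$ and $Y$;
* $(\varepsilon,\mu)(\Gamma_{K_0})\subset(\alpha,\nu)(T')$ for every root $\alpha$.

Let $\gamma\in\Gamma_{K_0}$ with $\varepsilon(\gamma)\ne1$, and let $\alpha$ be a root. Then there is a $t\in T'$ with
$$\alpha(t)=\varepsilon(\gamma),\qquad \operatorname{disc}t<\infty,\qquad \rho^0(\gamma)=gtg^{-1}\bmod U_{N_0}\ \text{ for all }g\in H(\mathcal O). \tag{5}$$
To see this, choose $t\in T'$ with $(\alpha,\nu)(t)=(\varepsilon,\mu)(\gamma)$, and perturb it inside $T_H\cap\ker\alpha$ to make it regular.

Theorem 3.1 over $K_0$ gives a set $Q_0$ and a cocycle $\kappa_0:\Gamma_{S\cup Q_0}\to P$. Put
$$\rho_{N_0}=\kappa_0\rho^0.$$
For $v\in S$, it is $\Pi$-conjugate to the reduction of $\rho_v$. We replace $\rho_v$ and $f_v$ by the corresponding conjugates, so that $\rho_v$ lifts $\rho_{N_0}|_{\Gamma_v}$.

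For $v\in Q_0$, (5) provides a lift $\rho_v:\Gamma_v\to\mathcal G$ that is of torus type or $H(\mathcal O)$-conjugate to root type, with $\operatorname{disc}t<\infty$. Using Theorem 3.1(2), we arrange that there are distinct places $w_\lambda\in Q_0$, for $\lambda\in\Lambda_0$, at which this lift is of torus type with $\tau\mapsto y_\lambda$. We call these places *special*.

## 6. Lifts of arbitrary precision

Let $K$ be the field cut out by $\mu_{p^3}$ and by the action of $\rho_{N_0}$ on $\mathfrak h_m$. Choose an element of $\Gamma_K\cap\Gamma_{K_0}$ on which $\kappa_0$ is trivial and $\varepsilon$ has infinite order. Let $\gamma_0$ be its $p$-th power. For each root $\alpha$ choose $t_\alpha$ satisfying (5) for $\gamma_0$, and put $D_0=\max_\alpha\operatorname{disc}t_\alpha$.

**Lemma 6.1.** *Let $\rho'$ be a level $N$ representation of $\Gamma_\Sigma$, with $N\geq3m$ and $\rho'\equiv\rho_{N_0}\bmod U_{3m}$. Let $L(\rho')\supset K$ be the field cut out by $(\rho',\varepsilon)$, and view its Galois group inside $\mathcal G/U_N\times\mathbb Z_p^\times$.*

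1. *$\operatorname{Gal}(L(\rho')/F)$ contains $\Pi/U_N\times1$.*
2. *$\operatorname{Gal}(L(\rho')/K)$ contains $U_{3m}/U_N\times1$ and the elements $\gamma_{\alpha,g}=(gt_\alpha g^{-1},\alpha(t_\alpha))$ for $g\in H(\mathcal O)$. All of these are killed by every homomorphism $\operatorname{Gal}(L(\rho')/K)\to\mathbb F_p$.*
3. *If $v\notin\Sigma$ and $\sigma_v$ is close enough to $\gamma_{\alpha,g}$, then $\rho'(\sigma_v)=gt_vg^{-1}\bmod U_N$ for some $t_v\in T(\mathcal O)$ with $\alpha(t_v)=q_v$ and $\operatorname{disc}t_v\le D_0$.*

*Proof.* (1) The $\tau_v$ for $v\in Q_0$ map into $\Pi/U_N\times1$ and generate it modulo $U_3$. By Lemma 4.1, $U_3/U_N$ lies in the Frattini subgroup.

(2) The group $U_m/U_N\times1$ fixes $K$, and its commutator subgroup contains $U_{3m}/U_N\times1$. By (5), $\gamma_{\alpha,g}$ differs from the image of $\gamma_0$ by an element of the latter group. Finally, $\gamma_0$ is a $p$-th power in $\Gamma_K$.

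(3) The homomorphism $T(\mathcal O)\to\mathcal G/U_N\times\mathcal O^\times$, $t\mapsto(gtg^{-1},\alpha(t))$, is open. This holds because $(\alpha,\nu)$ is open and $\nu$ has finite kernel on $\mathcal G/U_N$. Also $\operatorname{disc}$ is constant near $t_\alpha$. ∎

A *good representation of level $N\geq N_0$* is a homomorphism $\rho_N:\Gamma_\Sigma\to\mathcal G/U_N$, with $\Sigma\supset S\cup Q_0$ and $\rho_N\equiv\rho_{N_0}\bmod U_{3m}$, together with local lifts $r_v:\Gamma_v\to\mathcal G$ for $v\in\Sigma$ such that:

* for nonspecial $v\in S\cup Q_0$, $r_v$ is $U_{3m}$-conjugate to $\rho_v$;
* for $v=w_\lambda$, $r_v$ is $U_{3m}$-conjugate to a representation of torus type with $\tau_v\mapsto y_\lambda$;
* for all other $v$, $r_v$ is $H(\mathcal O)$-conjugate to a representation of root type with $\operatorname{disc}t\le D_0$.

Through each $r_v$ passes a conjugate of $f_v$, or of one of the families of §5. Since $\operatorname{disc}y_\lambda<\infty$ for $\lambda\in\Lambda_0$, **the defects of these families are bounded by a constant $D$ independent of $N$, $\Sigma$ and $\rho_N$.**

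**Proposition 6.2.** *Good representations exist at every level $N\geq N_0$.*

*Proof.* We have one at level $N_0$. Suppose $\rho_N$ is good. Put
$$\rho'=\rho_N\bmod U_{N+1-m},\qquad M=U_{N+1-m}/U_{N+1}\cong\mathfrak h_m,\qquad L=L(\rho').$$
Note that $pM=0$ and $N+1-m>3m$. Consider the lifting problem of Lemma 5.1 with $r=m$.

*Removing the obstruction.* For a special place $w$, let $L_w\subset H^1(\Gamma_w,M)$ consist of the unramified classes with values in $\mathfrak t/\varpi^m$. Twisting by such a class amounts to changing the Frobenius element $t$ in $r_w$, which preserves the required form.

Let $\psi\in H^1(L/F,M^*)$ be orthogonal to all $L_w$. By (2), $\psi(\tau_w)$ vanishes on $\mathfrak t$. Restrict $\psi$ to $\Pi/U_{N+1-m}$, using Lemma 6.1(1). As a module for this group, $M^*$ is $\mathfrak h^\vee/\varpi^m$. On $U_m$ the cocycle is a homomorphism, so it vanishes on $U_{3m}$. It thus defines a cocycle on $\Pi/U_{3m}$, whose pullback to $\Pi^\flat$ is constrained.

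By Proposition 4.2 and inflation–restriction, $\varpi^{2c_1}\psi=0$. Since $2c_1=m-1$, Lemma 5.1 gives $\operatorname{ob}(\psi)=0$. By (O2), we can change the $r_w$ at the special places so that $\operatorname{ob}$ kills all of $H^1(L/F,M^*)$.

*Adding primes.* By Lemma 4.1, $M$ is spanned by elements $X_i=g_iu_{\alpha_i}(x_i)g_i^{-1}$ with $g_i\in H(\mathcal O)$ and $x_i\in\varpi^{N+1-m}\mathcal O$. Take $\gamma_i=\gamma_{\alpha_i,g_i}$. Apply Lemma 2.1 to a finite Galois subextension of $L$ containing $K$, large enough that the Frobenius conditions imply the closeness needed in Lemma 6.1(3).

We obtain a level $N+1$ lift $\rho''$ of $\rho'$, of the required form at $\Sigma$. At each place $v$ of the new set $Q$,
$$\rho''(\tau_v)=X_i,\qquad z_v\,\rho''(\sigma_v)=g_it_vg_i^{-1}\bmod U_{N+1}$$
for some $z_v\in M$, with $t_v$ as in Lemma 6.1(3).

*Correcting Frobenius.* Apply Lemma 2.2 to these $z_v$, using a large finite subextension of $L(\rho'')$ and the elements $X_i$ and $\gamma_{\alpha_i,g_i}$. Its hypotheses hold by Lemma 6.1(2), since each $\tau_v$ with $v\in Q$ maps into $U_{3m}/U_{N+1}\times1$.

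Let $\rho_{N+1}$ be the twist of $\rho''$ by the resulting class $\eta$. At the places of $\Sigma$ it is $M$-conjugate to $\rho''$. At each $v\in Q\cup Q'$ it sends $\sigma_v$ to $g_it_vg_i^{-1}$ and $\tau_v$ to $g_iu_{\alpha_i}(x_i)g_i^{-1}$, with $t_v$ as in Lemma 6.1(3). So $\rho_{N+1}$ is good. ∎

## 7. Finite ramification

### Constants

By Lemma 6.1(1), every good $\rho_N$ has image $\mathcal J/U_N$ for one fixed group $\mathcal J\supset U_1$. Each block $\mathfrak a_E$ is an absolutely irreducible representation of $\mathcal J$. Write $\mathfrak a_r=\mathfrak a/\varpi^r$.

There is an integer $c\geq1$ with the following properties, for every good $\rho_N$, every $r\le N$, and $W=\mathfrak a_r$ or $\mathfrak a_r^*$.

* **(C1)** $H^0(\Gamma,W)$ has length at most $c$, and $\varpi^c$ kills $H^1(L(\rho_N)/F,W)$.
* **(C2)** A $\Gamma$-stable $\mathcal O$-submodule of $W$ not contained in $\varpi^{j+1}W$ contains $\varpi^{j+c}W$.

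For (C2), the $\mathcal O$-span of $\mathcal J$ has finite index in $\operatorname{End}(\mathfrak a)$ by Burnside's theorem.

For (C1), the groups $H^0$ and $H^1$ of $U_1$ on $\mathfrak a_E$ and $\mathfrak a_E^\vee$ vanish, by Lazard's comparison with Lie algebra cohomology [Laz, V.2.4] and Whitehead's lemma. As in the last paragraph of the proof of Proposition 4.2, $H^0(U_1,W)$ and $H^1(U_1,W)$ therefore have bounded order. Now use inflation–restriction for the normal subgroup $U_1/U_N\times1$.

Put
$$c_2=4c+\operatorname{val}(p),\qquad r=2c_2+1,$$
and fix a good $\rho_N$ with $N\geq2D+2r$.

### Selmer groups

For $v\in\Sigma$ let $Z_v=Z(f)$, where $f$ is the family through $r_v$. This lattice is saturated in $Z^1(\Gamma_v,\mathfrak h)$. So for $s\le r$, $Z_v/\varpi^s$ embeds in $Z^1(\Gamma_v,\mathfrak h_s)$, and it contains the coboundaries. Its image in $H^1(\Gamma_v,\mathfrak h_s)$ is our local Selmer condition. These conditions decompose over the blocks.

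**Proposition 7.1.** *We can enlarge $\Sigma$, keeping $\rho_N$ unchanged and good, so that $\varpi^{r-1}$ kills the dual Selmer group in $H^1(\Gamma_\Sigma,\mathfrak h_r^*)$.*

*Proof.* Fix a block $\mathfrak a$ of rank $d$, and let $\delta\geq0$ be the sum in (1). Let $\mathcal Z_s\subset Z^1(\Gamma_\Sigma,\mathfrak a_s)$ be the module of cocycles satisfying the local conditions. Let $\mathcal S_s\subset H^1(\Gamma_\Sigma,\mathfrak a_s^*)$ be the dual Selmer group. Write $\ell$ for length.

If $d_v$ is the rank of the $\mathfrak a$-part of $Z_v$, the local condition at $v$ has length $s(d_v-d)+\ell(H^0(\Gamma_v,\mathfrak a_s))$. The Greenberg–Wiles formula [NSW, 8.7.9] therefore gives
$$\ell(\mathcal Z_s)=\ell(\mathcal S_s)-\ell(H^0(\Gamma,\mathfrak a_s^*))+s(d+\delta). \tag{6}$$

Suppose $\psi\in\mathcal S_r$ and $\varpi^{r-1}\psi\neq0$. We will add one place so that $\ell(\mathcal Z_r)$ decreases and the other blocks are unaffected. This can happen only finitely often, so the proposition follows.

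*A Selmer class of large order.* Let $s=r-2c-1$. By saturation, $\mathcal Z_r[\varpi^s]\cong\mathcal Z_s$. The natural map $\mathcal S_s\to\mathcal S_r[\varpi^s]$ has kernel of length at most $c$, by (C1). Hence $\ell(\mathcal S_r)-\ell(\mathcal S_s)\geq r-s-c$. By (6),
$$\ell(\varpi^s\mathcal Z_r)=\ell(\mathcal Z_r)-\ell(\mathcal Z_s)\geq(r-s)-2c+(r-s)d>(r-s)d.$$
The module of coboundaries has $d$ generators, so its $\varpi^{r-s}$-torsion has length at most $(r-s)d$. Thus some $\phi\in\mathcal Z_r$ has $\varpi^s[\phi]\neq0$.

*Choosing the place.* Let $L=L(\rho_N)$. By (C1), the sets $\phi(\Gamma_L)$ and $\psi(\Gamma_L)$ are not contained in $\varpi^{3c+1}\mathfrak a_r$ and $\varpi^{3c+1}\mathfrak a_r^*$ respectively. By (C2), their $\mathcal O$-spans contain $\varpi^{4c}\mathfrak a_r$ and $\varpi^{4c}\mathfrak a_r^*$.

Fix a root $\alpha$ of $\mathfrak a$. Let $A:\mathfrak a\to\mathcal O$ be a surjective linear form that kills the root spaces and is proportional to $d\alpha$ on $\mathfrak t\cap\mathfrak a$. Let $B:\mathfrak a_r^*\to\mathcal O/\varpi^r$ be restriction to the line spanned by $X_\alpha$.

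Each of the homomorphisms $A\phi,B\psi:\Gamma_L\to\mathcal O/\varpi^r$ takes a value of valuation at most $4c$. So, for each of them, the subgroup where the valuation exceeds $c_2$ has index at least $p^2\geq4$. Two cosets of such subgroups cannot cover $\Gamma_L$. Hence $\gamma_{\alpha,1}$ has a preimage $\gamma\in\Gamma$ with
$$\operatorname{val}A\phi(\gamma)\le c_2,\qquad \operatorname{val}B\psi(\gamma)\le c_2.$$
By Chebotarev, choose $v\notin\Sigma$ with $\sigma_v$ so close to $\gamma$ that these inequalities hold for $\sigma_v$ and Lemma 6.1(3) applies.

Add $v$ to $\Sigma$, with the root type lift $\sigma_v\mapsto t_v$, $\tau_v\mapsto u_\alpha(0)$. The description of the family in §5 shows that the $\mathfrak a$-part of $Z_v$ is
$$\{\xi: A\xi(\sigma_v)=0,\ \ \xi(\tau_v)\in\mathcal OX_\alpha\}.$$
On the other blocks, $Z_v$ is the unramified condition.

*The length decreases.* Let $\mathcal Z_r'$ be the new module of cocycles. Those unramified at $v$ form the kernel of $\xi\mapsto A\xi(\sigma_v)$ on $\mathcal Z_r$. Because of $\phi$, this kernel has length at most $\ell(\mathcal Z_r)-(r-c_2)$.

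For $\xi\in\mathcal Z'_r$, write $\xi(\tau_v)=xX_\alpha$. By reciprocity, every multiple of $\xi$ pairs trivially at $v$ with the unramified class $\psi$. Locally, $\xi$ is the sum of an unramified cocycle and a cocycle with values in the line spanned by $X_\alpha$, which is isomorphic to $(\mathcal O/\varpi^r)(1)$. Local duality for this line gives $x\cdot B\psi(\sigma_v)=0$. So the possible $x$ form a module of length at most $c_2$. Therefore
$$\ell(\mathcal Z_r')\le\ell(\mathcal Z_r)-r+2c_2<\ell(\mathcal Z_r).\qquad∎$$

### End of the proof of the Main Theorem

Fix $\Sigma$ as in Proposition 7.1. For $v\in\Sigma$ and $\xi\in\varpi^{2D+r}Z_v$, let $r_v^\xi$ be the specialization of the family $f=\kappa r_v$ at the point $df^{-1}(\xi)$. For $j\geq2D+r$ and $\eta\in Z_v$ we have
$$r_v^{\xi+\varpi^j\eta}\equiv(1+\varpi^j\eta)\,r_v^\xi\pmod{U_{j+r}}. \tag{7}$$
Indeed, $x=df^{-1}(\xi)$ is divisible by $\varpi^{D+r}$, and $x'=df^{-1}(\varpi^j\eta)$ is divisible by $\varpi^{j-D}$. In a faithful matrix representation, Taylor expansion gives $\kappa(x+x')\equiv\kappa(x)+\varpi^j\eta\pmod{\varpi^{j+r}}$, while $\kappa(x)\equiv1\pmod{\varpi^r}$.

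We construct level $N'$ representations $\rho_{N'}$ of $\Gamma_\Sigma$ for all $N'\geq N$, with local lifts of the form $r_v^{\xi_v}$. We start with $\rho_N$ and $\xi_v=0$.

Given $\rho_{N'}$, put $j=N'+1-r$, and consider the problem of lifting $\rho_{N'}\bmod U_j$ to level $N'+1$. Its kernel is the fixed Galois module $\mathfrak h_r$. By Lemma 5.1 and Proposition 7.1, the obstruction kills the dual Selmer group. By (O1) and (O2), there is a lift $\rho_{N'+1}$ whose local restrictions are $(1+\varpi^j\eta_v)r_v^{\xi_v}$ with $\eta_v\in Z_v$. No conjugation is needed, because $Z_v$ contains the coboundaries. By (7), these restrictions lift to $r_v^{\xi_v+\varpi^j\eta_v}$, so the induction continues.

The $\rho_{N'}$ and the $\xi_v$ converge. The limit $\rho:\Gamma_\Sigma\to\mathcal G$ lifts $\bar\rho$ and has multiplier $\mu$. At each $v\in S$ it is conjugate to a specialization of $f_v$. By Lemma 6.1(1) its image contains $U_1$, which is Zariski dense in $H_E$. ∎

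## 8. Proofs of the theorems and corollaries

We enlarge the coefficient ring freely.

Families come from smooth points. Suppose $\rho_v$ is a smooth point of the generic fibre of a quotient of the local lifting ring with multiplier $\mu$, and that the tangent space contains the coboundaries. Then $\rho_v$ has a neighbourhood isomorphic to a polydisc, and this gives a family $f_v$ with $V(f_v)$ equal to the tangent space.

At an archimedean place we use the conjugation orbit of $\rho_v$. It contributes $-\dim\mathfrak a_E^{\Gamma_v}$ to (1). At a finite place, if the tangent space is all of $Z^1(\Gamma_v,\mathfrak h_E)$, the local Euler characteristic formula bounds the contribution to (1) from below by
$$0\quad(v\nmid p),\qquad [F_v:\mathbb Q_p]\operatorname{rank}\mathfrak a\quad(v\mid p). \tag{8}$$

**Proof of Theorem B.** The generic fibres in the statement are generically smooth [BG, Theorem A]. So we may move each $\rho_v$ to a smooth point of the prescribed component. For finite $v\nmid p$ we use (8).

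Let $n_{\mathfrak a}$ be the number of positive roots of $\mathfrak a$. For $v\mid p$, the tangent space consists of the cocycles with class in $H^1_g(\Gamma_v,\mathfrak h_E)$. By [BK, §3] and regularity,
$$\dim H^1_g(\Gamma_v,\mathfrak a_E)\geq\dim H^1_f(\Gamma_v,\mathfrak a_E)=\dim\mathfrak a_E^{\Gamma_v}+[F_v:\mathbb Q_p]\,n_{\mathfrak a}.$$
So $v$ contributes at least $[F_v:\mathbb Q_p]\,n_{\mathfrak a}$.

Every involution of $\mathfrak a_E$ has a fixed space of dimension at least $n_{\mathfrak a}$, so oddness forces equality on each block. Each of the $[F:\mathbb Q]$ real places therefore contributes $-n_{\mathfrak a}$. Thus (1) holds, and the Main Theorem applies. ∎

For the remaining results we must match local multipliers with a global one.

**Lemma 8.1.** *Let $G$ be split and connected, with $H$ simply connected. Let $S$ be so large that the ring of $S$-integers has class number one. Let $\mu_0$ be a lift of $\nu\bar\rho$ unramified outside $S$, and let $\rho_v$ be any lifts of $\bar\rho|_{\Gamma_v}$ for $v\in S$.*

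*Then there are a finite set $S'\supset S$, a character $\theta:\Gamma_{S'}\to(G/H)(\overline{\mathbb Z}_p)$ of $p$-power order, and local lifts with multiplier $\mu_0\theta$ at all places of $S'$. At $v\in S$ the new lift is a central twist of $\rho_v$. The twist is unramified if $\nu\rho_v/\mu_0$ has finite image on inertia.*

*Proof.* The character $\theta_v=\nu\rho_v/\mu_0$ factors through the pro-$p$ abelianization of $\Gamma_v$, which is the product of a finite group and a free $\mathbb Z_p$-module. The connected centre of $G$ is isogenous to $G/H$. So a central twist with trivial reduction makes $\theta_v$ of finite order. The twist can be taken unramified in the case stated.

Let $K$ be the field cut out by $\bar\rho$, and let $\mathcal P$ be the set of places outside $S$ that split completely in $K$. Write a hat for pro-$p$ completion, and $k_v$ for the residue field at $v$. By class field theory, the maximal abelian pro-$p$ extension unramified outside $S\cup\mathcal P$ has Galois group
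$$\Big(\prod_{v\in S}\widehat{F_v^\times}\times\prod_{v\in\mathcal P}\widehat{k_v^\times}\Big)\Big/\big(\mathcal O_{F,S}^\times\otimes\mathbb Z_p\big).$$

An $S$-unit that is a $p^a$-th power at all places of $\mathcal P$ is a local $p^a$-th power at a density one set of primes of $K$. It is therefore a $p^{a-1}$-th power in $K$ [NSW, 9.1.11]. Since $\mathcal O_{F,S}^\times\otimes\mathbb Z_p$ embeds in $\mathcal O_{K,S}^\times\otimes\mathbb Z_p$, it follows that it embeds in the second product. Hence the first product embeds in the Galois group.

So $\prod\theta_v$ extends to a global character $\theta$ of $p$-power order. At the finitely many places outside $S$ where $\theta$ ramifies, $\bar\rho$ is locally trivial. There we obtain a local lift by composing $\mu_0\theta$ with a section of $T\to G/H$. ∎

**Proof of Theorem A.** If $G$ is a torus, use the Teichmüller lift. Otherwise choose a central extension $\tilde G\to G$ by a split torus, with $\tilde G^{\rm der}$ simply connected. By Tate's theorem $H^2(\Gamma,\mathbb Q/\mathbb Z)=0$ [Ser, §6], $\bar\rho$ lifts to $\tilde G(\overline{\mathbb F}_p)$.

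Lifts at real places exist for $\tilde G$. For odd $p$ this follows from smoothness. For $p=2$, lift the given involution to $\tilde G$ with the correct reduction, and divide by a central square root of its square. So we may assume that $H$ is simply connected. For $\mathrm{GL}_n$ the hypothesis at $p=2$ always holds, since an involution in characteristic $2$ is conjugate to a permutation matrix.

At every finite place, the unrestricted local lifting ring is flat over $\mathbb Z_p$ with reduced generic fibre. For $v\nmid p$ this is [DHKM], and for $v\mid p$ it is [PQ, Theorem 1.1]. In particular local lifts exist. Apply Lemma 8.1 with $\mu_0$ the Teichmüller lift, put $\mu=\mu_0\theta$, and replace $S$ by $S'$.

At each finite $v\in S$, move $\rho_v$ to a smooth point on the same geometric component of the unrestricted generic fibre. This does not change its multiplier on the torsion of the pro-$p$ abelianization. So a central twist restores the multiplier $\mu$, and twisting preserves smoothness.

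In characteristic zero, the formal group of $G$ is the product of those of $H$ and of the centre. Hence $\rho_v$ is also a smooth point of the lifting space with fixed multiplier, with tangent space $Z^1(\Gamma_v,\mathfrak h_E)$.

By (8), condition (1) holds for function fields. For number fields the sum is at least $([F:\mathbb Q]-r_1-r_2)\operatorname{rank}\mathfrak a\geq0$, where $r_1+r_2$ is the number of archimedean places. The Main Theorem applies. ∎

**Proof of Corollary C.** The lift in Theorem A is absolutely irreducible and finitely ramified, with determinant of finite order. By L. Lafforgue's theorem [Laf] it is attached to a cuspidal automorphic representation. ∎

**Proof of Corollary D.** Necessity is clear. Conversely, let $\rho_p$ be a regular de Rham lift. Its similitude character agrees with some $\varepsilon^w$ on an open subgroup of inertia. Lifts at the other finite places exist by [DHKM].

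An involution of similitude $-1$ in characteristic zero is odd, since its centralizer in $\mathrm{Sp}_{2g}$ is $\mathrm{GL}_g$. For odd $p$, any involution lifting the image of complex conjugation has similitude $-1$. For $p=2$, write that image as $1+X$ with $X^2=0$. The image of $X$ is isotropic, so in a suitable symplectic basis
$$1+X=\begin{pmatrix}1&B\\0&1\end{pmatrix}$$
with $B$ symmetric. If $\tilde B$ is a symmetric lift of $B$, then $\begin{pmatrix}1&\tilde B\\0&-1\end{pmatrix}$ is an involution of similitude $-1$ lifting $1+X$.

Now apply Lemma 8.1, with $\mu_0$ equal to $\varepsilon^w$ times a Teichmüller character. The twist at $p$ is unramified, so Theorem B applies. ∎

**Proof of Corollary E.** The irreducible case is Serre's conjecture [KW]. Let $\bar\rho$ be reducible. Its restriction to $\Gamma_p$ has a crystalline lift with distinct weights [EG, Theorem 1.2.2]. The proof of Corollary D with $g=1$ then gives an irreducible, odd, geometric lift with distinct weights.

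By Pan's theorem [Pan, Theorem 1.0.2], which builds on work of Skinner and Wiles, such a residually reducible representation has the form $\rho_f\otimes\varepsilon^j$ for a cuspidal eigenform $f$ when $p\ge5$. Replace $\varepsilon^j$ by the Teichmüller lift of its reduction. This does not change the reduction of the lattice, and the result is the representation attached to a newform. ∎

The same deduction applies to $p=3$ and $p=2$ if one uses the cases of the Fontaine–Mazur conjecture announced in the preprints [Zha] and [OAI].
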